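\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amsfonts,amssymb,a4}

\newcommand{\C}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\PU}{\mathrm{PU}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\CZ}{\mathrm{CZ}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\ii}{\mathrm{i}}

\newtheorem{remark}{Remark}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newenvironment{proof}{\paragraph{Proof:}}{\hfill$\Box$\medskip}

\begin{document}
\title{Self-correcting compositions of quantum gates and a Solovay--Kitaev theorem without calibration}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study whether a universal set of quantum gates can correct its own systematic errors when every gate is faulty and the errors are unknown and unrelated to one another. We prove that it can, up to a single change of basis, which is unavoidable. If the errors are unitary, repeatable and below a constant threshold, any target is reached to accuracy $\varepsilon$ by a sequence of $\mathrm{polylog}(1/\varepsilon)$ gates that does not depend on the errors. No inverses, ancillas, measurements or trusted gates are used. By comparison, calibrating a gate to the same accuracy takes $\Omega(1/\varepsilon)$ applications of it. The result extends to circuits on any number of qubits, with a threshold independent of their size. \\ \\
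{\bf Keywords:} Solovay--Kitaev theorem, composite pulses, systematic errors, self-correcting sequences, word maps.
\end{abstract}

\section{Introduction}

Given a tuple of gates $f=(f_1,\ldots,f_s)$ that is \emph{universal}, meaning that it generates a dense subgroup of $\PU(d)$, the Solovay--Kitaev theorem approximates any target $U$ to accuracy $\varepsilon$ by a composition
\begin{equation}\label{eq:sk}
 w(f)=f_{i_1}f_{i_2}\cdots f_{i_L},\qquad L=\mathcal{O}\big(\log^c(1/\varepsilon)\big).
\end{equation}
For gate sets closed under inversion, the standard algorithm has $c<4$ \cite{DN}. This has been lowered to about $1.44$ \cite{Kup} and, on one qubit, to about $1.14$ \cite{Yeh}. Inverses were first dispensed with for sets containing an exact irreducible finite group \cite{SCHL,BO}, and then for all universal sets, with $c=\mathcal{O}(\log d)$ \cite{BGT} and $c<3$ on one qubit \cite{BSZ}.

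All these algorithms need to know the gates at least as accurately as they approximate the target. A device, however, executes some nearby tuple $h=(h_1,\ldots,h_s)$, and the errors add up along \eqref{eq:sk}. Even if each gate repeats exactly the same error every time, learning it to accuracy $\varepsilon$ takes $\Omega(1/\varepsilon)$ applications \cite{HKOT}, exponentially more than the sequence itself contains. Fault-tolerant computation handles these errors along with far more general ones \cite{AB}, at the price of an encoding and a supply of ancillas.

The alternative is to design compositions in which the unknown errors cancel. This has a long history in magnetic resonance \cite{Lev}, and arbitrarily accurate sequences are available in several models. Each of them relies on some gates being exact or on some errors being related. Thus, the sequences of \cite{BHC} treat errors of a prescribed form, such as a common over-rotation, and those of \cite{TMB} need a perfect control or two controls with correlated errors. The threshold result of \cite{RG} assumes relations between the errors of different gates, and so do dynamically corrected gates \cite{KV,KLV}. A two-qubit gate can be freed from an arbitrary systematic error if the one-qubit gates are accurate \cite{CK}.

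When nothing is assumed about the errors there is an obstruction, expressed by the no-go theorem of Khodjasteh and Viola for black-box corrected gates \cite{KV}. In its simplest form it is the identity
\begin{equation}\label{eq:gauge}
 w(VfV^{-1})=V\,w(f)\,V^{-1},
\end{equation}
which shows that no sequence can undo a change of basis common to all the gates. Such a change of frame is familiar from gate set tomography \cite{GST}. It cancels between consecutive operations and does not accumulate. The question that remains is whether all the other errors can be removed. That is, one asks for short words $w$, independent of $h$, such that
\begin{equation}\label{eq:goal}
 w(h)=V_h\,U\,V_h^{-1}+\mathcal{O}(\varepsilon)\qquad\mbox{for all $h$ near $f$},
\end{equation}
where neither the neighbourhood nor the frame $V_h$ depends on $U$ or $\varepsilon$. Much is known for $U=1$, where the frame plays no role. Eulerian cycles \cite{VK} and the self-correcting sequences of \cite{BGT} cancel arbitrary errors to first order, and there are nontrivial words with inverses that are uniformly close to the identity \cite{Thom}. For general targets the question has, to our knowledge, remained open even on one qubit.

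In this paper we answer it affirmatively for every universal gate set in every dimension (Proposition \ref{prop:main}). The words contain no inverses and satisfy \eqref{eq:sk} with $c=\mathcal{O}(\log d)$, the same order of growth that is obtained in \cite{BGT} for gates known exactly. They come from iterating one substitution that squares the errors of the Clifford$+T$ gates up to a change of frame. We also treat circuits on many qubits and errors that couple the system to an environment.

\section{Composition and self-correction}

Let $d\ge2$ and $G=\PU(d)$. We represent elements of $G$ by unitary matrices and use the bi-invariant distance
\[
 \dist(U,U')=\min_\theta\|U-e^{\ii\theta}U'\|,
\]
where $\|\cdot\|$ is the operator norm. The distance between two tuples is the largest distance between corresponding entries. The group $G$ acts on the space $\g$ of traceless skew-Hermitian matrices by $\gamma\cdot X=\gamma X\gamma^{-1}$.

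A \emph{word} is an element of the free group on $x_1,\ldots,x_k$. Its length is $|w|$, and it is \emph{positive} if it contains no inverse letter. Fix a tuple $g\in G^k$ and let $\Gamma$ be the group it generates. We call $w(g)$ the \emph{value} of $w$, and we call $w$ a \emph{relator} if $w(g)=1$. The \emph{first variation} of $w$ is the linear map $z(w):\g^k\to\g$ determined by
\begin{equation}\label{eq:cocycle}
 z(x_i)(e)=e_i,\qquad z(uv)=z(u)+u(g)\cdot z(v).
\end{equation}
In particular, $z(u^{-1})=-u(g)^{-1}\cdot z(u)$. If $w$ is positive and $h_i=\exp(e_i)g_i$, then $w(h)w(g)^{-1}$ is a product of $|w|$ factors $\exp(Y_j)$, where each $Y_j$ is a unitary conjugate of some $e_i$ and $\sum_jY_j=z(w)(e)$. Taylor's formula for $t\mapsto\prod_j\exp(tY_j)$ gives, for any skew-Hermitian $Y_j$,
\begin{equation}\label{eq:taylor}
 \Big\|\prod_j\exp(Y_j)-I-\sum_jY_j\Big\|\le\frac12\Big(\sum_j\|Y_j\|\Big)^2 .
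\end{equation}

\begin{definition}\label{def:sc}
The tuple $g$ is \emph{self-correcting} if there are positive words $\phi_1,\ldots,\phi_k$ and a linear map $b:\g^k\to\g$ such that
\begin{equation}\label{eq:sc}
 \phi_i(g)=g_i\qquad\mbox{and}\qquad z(\phi_i)=(1-g_i)\cdot b,\qquad i=1,\ldots,k.
\end{equation}
\end{definition}

\begin{remark}
Since $e^bg_ie^{-b}=\exp(b)\exp(-g_i\cdot b)\,g_i$, condition \eqref{eq:sc} says that, to first order, the errors of all the compositions $\phi_i(h)$ are one and the same change of frame.
\end{remark}

To construct such words we prepend relators to the gates. This leaves their values unchanged and modifies their errors. The available modifications form the set
\[
 M=\{z(r): r \mbox{ is a relator}\}.
\]
For relators $r,r'$ and any word $v$, rule \eqref{eq:cocycle} gives
\begin{equation}\label{eq:module}
 z(rr')=z(r)+z(r'),\qquad z(r^{-1})=-z(r),\qquad z(vrv^{-1})=v(g)\cdot z(r).
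\end{equation}
Hence $M$ is a module over the ring $\Lambda\subset\mathrm{End}(\g)$ of \emph{integer} combinations of elements of $\Gamma$. We write $\equiv$ for equality modulo $M$.

We want to average errors over finite groups, and for this we need division. To see how it can arise from integer combinations, take one qubit and the gates
\[
 H=\frac1{\sqrt2}\begin{pmatrix}1&1\\1&-1\end{pmatrix},\qquad T=\begin{pmatrix}1&0\\0&e^{\ii\pi/4}\end{pmatrix}.
\]
On $\g\simeq\mathbb{R}^3$, the element $\gamma=THT^3H$ is the product of rotations by $\pi/4$ and $3\pi/4$ about perpendicular axes. Its trace is
\[
 \cos\frac\pi4+\cos\frac{3\pi}4+\cos\frac\pi4\cos\frac{3\pi}4=-\frac12,
\]
so its eigenvalues are $1,\lambda,\lambda^{-1}$ with $\lambda+\lambda^{-1}=-3/2$. The numbers $p_n=2^n(\lambda^n+\lambda^{-n})$ satisfy $p_0=2$, $p_1=-3$ and $p_{n+1}=-3p_n-4p_{n-1}$. If $\tau_n$ is the trace of the rotation $\gamma^n$, it follows that
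\begin{equation}\label{eq:odd}
 2^n\tau_n=2^n+p_n\quad\mbox{is an odd integer for every } n\ge1 .
\end{equation}
For instance, $\tau_3=17/8$. By Schur's lemma, the twelve conjugates of $\gamma^3$ under the tetrahedral subgroup of the Clifford group add up to $4\tau_3\,\Id=\frac{17}2\Id$. Therefore $\frac12\Id\in\Lambda$, and the first-order error of any relator can be halved by composition alone, without being known. The next statement shows how this is used.

\begin{proposition}\label{prop:avg}
Let $g_1,\ldots,g_k$ have finite order.
\begin{enumerate}
\item[(i)] Suppose that there are $\gamma_1=1,\gamma_2,\ldots,\gamma_N\in\Gamma$ with $\sum_\nu\gamma_\nu\cdot X=0$ for all $X\in\g$. Then every word has the same value and the same first variation as some positive word.
\item[(ii)] Suppose that $\frac12\Id\in\Lambda$, and let $K\subset\Gamma$ be a subgroup whose order is a power of two. For each $\kappa\in K$ choose a word $[\kappa]$ with value $\kappa$, and put $\mu_K=|K|^{-1}\sum_{\kappa\in K}z([\kappa])$. Then
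\begin{equation}\label{eq:avg}
 z(u)\equiv(1-u(g))\cdot\mu_K\qquad\mbox{for every word $u$ with } u(g)\in K .
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
(i) By \eqref{eq:cocycle}, it is enough to treat the words $x_i^{-1}$. Since the generators have finite order, we can choose positive words $v_\nu$ and $v_\nu'$ with values $\gamma_\nu^{-1}$ and $\gamma_\nu$. If $n_i$ is the order of $g_i$, then
\[
 u=x_i^{n_i}\,v_2v_2'\cdots v_Nv_N'
\]
is a positive relator. For each $\nu$ it can be cut as $u=u_\nu u_\nu'$ with $u_\nu(g)=\gamma_\nu^{-1}$, where $u_1$ is empty. The cyclic shift $u_\nu'u_\nu=u_\nu^{-1}uu_\nu$ is a positive relator with first variation $\gamma_\nu\cdot z(u)$. Consequently
\begin{equation}\label{eq:y}
 y_i=(u_1'u_1)(u_2'u_2)\cdots(u_N'u_N)
\end{equation}
is a positive relator with $z(y_i)=0$. It begins with $x_i$, so $x_i^{-1}y_i$ is positive. This word has the value and the first variation of $x_i^{-1}$.

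(ii) For $\kappa\in K$, the word $r_\kappa=u\,[\kappa]\,[u(g)\kappa]^{-1}$ is a relator, and
\[
 z(r_\kappa)=z(u)+u(g)\cdot z([\kappa])-z([u(g)\kappa]).
\]
As $\kappa$ runs through $K$, so does $u(g)\kappa$. Averaging gives
\begin{equation}\label{eq:omega}
 \omega_K(u):=z(u)-(1-u(g))\cdot\mu_K=\frac1{|K|}\sum_{\kappa\in K}z(r_\kappa).
\end{equation}
The right-hand side belongs to $M$, because $|K|^{-1}\Id\in\Lambda$.
\end{proof}

\begin{remark}
The average in (ii) is the classical one by which an approximate representation is improved to an exact one \cite{GKR,Kaz}. What is new is that the faulty gates carry it out themselves. The mechanism in (i) is that of Eulerian decoupling \cite{VK} and of the sequences in \cite{BGT}, and cyclic shifts are put to a similar use in \cite{PAL}. The growth of denominators seen in \eqref{eq:odd} is well known in exact synthesis \cite{GS}.
\end{remark}

We now choose gates to which both parts apply. Let $T_j$, for $1\le j\le d$, multiply the $j$-th coordinate of $\C^d$ by $e^{\ii\pi/4}$. Let $H_j$, for $1\le j<d$, act as $H$ on the coordinates $j,j+1$ and fix the others. The tuple
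\begin{equation}\label{eq:std}
 g=(T_1,\ldots,T_d,H_1,\ldots,H_{d-1})
\end{equation}
is universal. Indeed, $H$ and $T$ generate a dense subgroup of $\PU(2)$ \cite{Boy}. Commutators of words in $H_j$ and $T_{j+1}$ are therefore dense in the copy of $\SU(2)$ on the coordinates $j,j+1$, and these copies generate $\SU(d)$.

\begin{proposition}\label{prop:std}
The tuple \eqref{eq:std} is self-correcting for every $d\ge2$. The lengths of the words $\phi_i$ and the norm of $b$ can be bounded by a polynomial in $d$.
\end{proposition}

\begin{proof}
We construct the words here and count their letters in the Appendix. The group $\Gamma$ contains the sign changes $Z_j=T_j^4$ and the transpositions $S_j=H_jZ_{j+1}H_j$, and hence all signed permutation matrices.

\emph{Step 1: positive words.} For $0\le l<\lceil\log_2d\rceil$, form the diagonal matrix whose $j$-th entry is $-1$ or $1$ according as the $l$-th binary digit of $j-1$ is $1$ or $0$. These matrices generate a subgroup $A\subset\Gamma$ whose order is a power of two smaller than $2d$. Any two coordinates receive opposite signs from some element of $A$. Thus
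\[
 \Delta=\frac1{|A|}\sum_{a\in A}a\in\mathrm{End}(\g)
\]
is the projection onto the diagonal matrices. If $R$ is the cyclic shift of the coordinates, then $\sum_{j=0}^{d-1}R^j\cdot\Delta X=(\operatorname{tr}X)I=0$ for $X\in\g$. The elements $R^ja$ therefore satisfy the hypothesis of Proposition \ref{prop:avg}(i).

\emph{Step 2: division by two.} For $j<l$ and $\alpha\in\{x,y,z\}$, let $\xi^\alpha_{jl}\in\g$ equal $\ii\sigma_\alpha$ on the coordinates $j,l$ and zero elsewhere, where $\sigma_\alpha$ is a Pauli matrix. Let $P^\alpha_{jl}$ be the projection onto its line, orthogonal for the Frobenius inner product, and write $P=P^x_{12}$. Each of these lines is the image of the line of $\xi^x_{12}$ under an element of $\Gamma$: apply $1$, $T_2^2$ or $H_1$, and then a permutation. Hence each $P^\alpha_{jl}$ is conjugate to $P$ under $\Gamma$.

The operator $(1-Z_1)(1-Z_2)$ multiplies the entries $(1,2)$ and $(2,1)$ of a matrix by $4$ and annihilates the others. Since $S_1$ fixes $\xi^x_{12}$ and negates $\xi^y_{12}$, we have
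\[
 8P=(1+S_1)(1-Z_1)(1-Z_2)\in\Lambda .
\]
The element $\gamma=T_2H_1T_2^3H_1$ acts on the span of the three $\xi^\alpha_{12}$ as the rotation considered above. Choose $c_\alpha\in\Gamma$ taking the line of $\xi^x_{12}$ to that of $\xi^\alpha_{12}$. Then $Pc_\alpha^{-1}\gamma^nc_\alpha P$ is $P$ times the $\alpha$-th diagonal entry of the $n$-th power of this rotation, so
\begin{equation}\label{eq:sandwich}
 64\,\tau_nP=\sum_\alpha(8P)\,c_\alpha^{-1}\gamma^nc_\alpha\,(8P)\in\Lambda .
\end{equation}
The projections $P^x_{jl}$ and $P^y_{jl}$ add up to $\Id-\Delta$. For traceless $X$, the $j$-th diagonal entry of $\sum P^z_{\cdot\cdot}X$ is $\frac12\sum_l(X_{jj}-X_{ll})=\frac d2X_{jj}$. Therefore
\begin{equation}\label{eq:frame}
 \sum_{j<l}\big(d\,P^x_{jl}+d\,P^y_{jl}+2P^z_{jl}\big)=d\,\Id .
\end{equation}
Adding conjugates of \eqref{eq:sandwich} according to \eqref{eq:frame}, we get $64d\,\tau_n\Id\in\Lambda$. Given $m\ge1$, write $d=2^vd'$ with $d'$ odd and take $n=m+v+6$. By \eqref{eq:odd}, $64d\,\tau_n=q/2^m$ with $q$ an odd integer. Since $\Id\in\Lambda$ and $q$ is coprime to $2^m$, B\'ezout's identity gives $2^{-m}\Id\in\Lambda$.

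\emph{Step 3: a common frame.} Each generator $g_i$ lies, together with $A$, in a subgroup $K_i\subset\Gamma$ whose order is a power of two not exceeding $16|A|$. If $g_i=T_j$, take the abelian group generated by $A$ and $T_j$. If $g_i=H_j$, note that the matrices $H_j,Z_j,Z_{j+1}$ generate a dihedral group $D_j$ of order $16$. Every element of $A$ is the product of an element of $D_j$ and a matrix commuting with $D_j$. So $A$ normalises $D_j$, and we take for $K_i$ the image of $AD_j$ in $G$.

Fix a word $[\kappa]$ for each element of these groups. Applying \eqref{eq:avg} to $K_i$ and to $A$ gives
\[
 (1-a)\cdot\mu_{K_i}\equiv z([a])\equiv(1-a)\cdot\mu_A,\qquad a\in A .
\]
By Step 2 we may average this congruence over $A$, which yields $(1-\Delta)(\mu_{K_i}-\mu_A)\equiv0$. With $t_i=\Delta(\mu_{K_i}-\mu_A)$, we have $\mu_{K_i}\equiv\mu_A+t_i$, and \eqref{eq:avg} for $u=x_i$ becomes
\begin{equation}\label{eq:almost}
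 z(x_i)\equiv(1-g_i)\cdot(\mu_A+t_i).
\end{equation}
The maps $t_i$ take diagonal values, and it remains to replace them by a single one. There is a unique linear map $t$ with traceless diagonal values such that, for $j=1,\ldots,d-1$,
\[
 t_{jj}-t_{j+1,j+1}=(t_i)_{jj}-(t_i)_{j+1,j+1},\qquad\mbox{where } g_i=H_j .
\]
If $g_i=H_j$, the values of $t-t_i$ are scalar on the coordinates $j,j+1$, so they commute with $g_i$. If $g_i=T_j$, they commute with $g_i$ because they are diagonal. In both cases $(1-g_i)\cdot t_i=(1-g_i)\cdot t$.

Put $b=\mu_A+t$. By \eqref{eq:almost}, there is a relator $r_i$ with $z(r_i)=(1-g_i)\cdot b-z(x_i)$. The word $r_ix_i$ then satisfies \eqref{eq:sc}, and by Step 1 it can be replaced by a positive word $\phi_i$.
\end{proof}

\section{Families of sequences that need no calibration}

The compositions $\phi_i(h)$ are again faulty versions of the gates $g_i$, so the construction can be applied to its own output. We define positive words by the recurrence
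\begin{equation}\label{eq:rec}
 \phi_i^{(0)}=x_i,\qquad \phi_i^{(n+1)}=\phi_i\big(\phi_1^{(n)},\ldots,\phi_k^{(n)}\big),\qquad n=0,1,2,\ldots
\end{equation}
Let $\ell\ge2$ bound the lengths of the $\phi_i$, so that $|\phi_i^{(n)}|\le\ell^n$. Let $\beta$ be such that $\|b(e)\|\le\beta\max_i\|e_i\|$, and put
\[
 B=20(\ell+\beta)^2 .
\]

\begin{proposition}\label{prop:iter}
Let $g$ be self-correcting, and let $h\in G^k$ satisfy $\dist(h,g)\le\delta\le1/(2B)$. Then there is $V\in G$ with $\dist(V,1)\le B\delta$ such that
\[
 \dist\big(\phi^{(n)}(h),VgV^{-1}\big)\le(B\delta)^{2^n}\le2^{-2^n}\qquad\mbox{for all } n\ge0 .
\]
\end{proposition}

\begin{proof}
Consider first one step. For a suitable choice of phase, the eigenvalues of $h_ig_i^{-1}$ have arguments of modulus at most $2\arcsin(\delta/2)\le\pi\delta/2$. Taking the logarithm and removing its trace, we write $h_i=\exp(e_i)g_i$ in $G$, with $e_i\in\g$ and $\|e_i\|\le\pi\delta$. Let $b=b(e)$. By \eqref{eq:taylor} and \eqref{eq:sc}, the matrices
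\[
 \phi_i(h)\phi_i(g)^{-1}\qquad\mbox{and}\qquad e^bg_ie^{-b}g_i^{-1}
\]
differ from $I+b-g_i\cdot b$ by at most $\frac12(\ell\pi\delta)^2$ and $\frac12(2\beta\pi\delta)^2$, respectively. Hence
\begin{equation}\label{eq:step}
 \dist\big(\phi(h),e^bge^{-b}\big)\le B\delta^2,\qquad\dist(e^b,1)\le\pi\beta\delta .
\end{equation}
Now let $V_0=1$ and $\delta_n=\dist(\phi^{(n)}(h),V_ngV_n^{-1})$. Apply \eqref{eq:step} to the tuple $V_n^{-1}\phi^{(n)}(h)V_n$, and put $V_{n+1}=V_ne^b$ with the corresponding $b$. In view of \eqref{eq:gauge},
\[
 \delta_{n+1}\le B\delta_n^2,\qquad\dist(V_{n+1},V_n)\le\pi\beta\delta_n .
\]
By induction, $B\delta_n\le(B\delta)^{2^n}$ and $\delta_{n+1}\le\delta_n/2$. The sequence $V_n$ therefore has a limit $V$, with $\dist(V,V_n)\le2\pi\beta\delta_n$. This gives $\dist(V,1)\le B\delta$ and
\[
 \dist\big(\phi^{(n)}(h),VgV^{-1}\big)\le(1+4\pi\beta)\delta_n\le B\delta_n,
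\]
as required.
\end{proof}

The limit is a conjugate of a tuple that we know exactly, whatever $h$ was. We can therefore compile for $g$ in the ordinary way. We use the Solovay--Kitaev theorem in the following form \cite{DN}: over a fixed finite, inverse-closed set generating a dense subgroup of $\SU(d)$, any element can be approximated within $\varepsilon$ by a word of length $\mathcal{O}(\log^4(1/\varepsilon))$, found in $\mathrm{polylog}(1/\varepsilon)$ operations. It applies to the determinant-one representatives of the gates \eqref{eq:std} and their inverses. These gates have order $2$ or $8$, so the word can be made positive at the cost of a factor $7$ in its length. This leads to our main result.

\begin{proposition}\label{prop:main}
For every $d\ge2$ there is an exponent $c_d=\mathcal{O}(\log d)$ with the following property. Let $f\in G^s$ be universal and let $\eta>0$. There are constants $\rho,C>0$ and, for each $h\in G^s$ with $\dist(h,f)\le\rho$, a frame $V_h\in G$ with $\dist(V_h,1)\le\eta$, such that for every $U\in G$ and $0<\varepsilon<1/2$ some positive word $w$ satisfies
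\[
 |w|\le C\log^{c_d}(1/\varepsilon)\qquad\mbox{and}\qquad\sup_{\dist(h,f)\le\rho}\dist\big(w(h),V_hUV_h^{-1}\big)\le\varepsilon .
\]
For fixed $f$ and $\eta$, the word is computed from $U$ and $\varepsilon$ in $\mathrm{polylog}(1/\varepsilon)$ operations.
\end{proposition}

\begin{proof}
Let $g$ be the tuple \eqref{eq:std} and put $\delta=\min(\eta,1/2)/B$. A nonempty closed subsemigroup of a compact group is a group, so positive words in $f$ are dense in $G$. Choose a tuple $v$ of positive words with $\dist(v(f),g)\le\delta/2$. Let $L_0\ge1$ bound their lengths and set $\rho=\delta/(2L_0)$. If $\dist(h,f)\le\rho$, then $\dist(v(h),g)\le\delta$. We take for $V_h$ the frame that Proposition \ref{prop:iter} assigns to $v(h)$.

Given $U$ and $\varepsilon$, compute a positive word $u$ with $\dist(u(g),U)\le\varepsilon/2$ and $|u|\le L$, where $1\le L=\mathcal{O}(\log^4(1/\varepsilon))$. Let $n$ be the least integer with $2^n\ge\log_2(2L/\varepsilon)$, and put $w=u\big(\phi^{(n)}(v)\big)$. This word does not depend on $h$, and
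\[
 \dist\big(w(h),V_hUV_h^{-1}\big)\le L\,2^{-2^n}+\frac\varepsilon2\le\varepsilon .
\]
Its length is at most $L_0L\ell^n\le L_0L\,\big(2\log_2(2L/\varepsilon)\big)^{\log_2\ell}$. We may thus take $c_d=4+\log_2\ell$, which is $\mathcal{O}(\log d)$ by Proposition \ref{prop:std}. The words $v$ and $\phi$ are fixed, so $w$ is obtained from $u$ by substitution alone.
\end{proof}

This establishes \eqref{eq:goal}. Universality is clearly necessary, the frame cannot be omitted because of \eqref{eq:gauge}, and counting words shows that some targets require length $\Omega(\log(1/\varepsilon))$. The gates $f$ enter only through the choice of $v$, so a bounded number of their digits suffices for every accuracy. In particular, their entries need not be computable.

As regards cost, the threshold $1/(2B)$ for the gates \eqref{eq:std} is at least an inverse polynomial in $d$. We have not optimised the words $\phi_i$. The threshold they give is very small, and the exponent is much larger than those available for known gates in low dimension.

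\section{Examples and applications}

We first exhibit a gate set that cannot correct itself. We then turn to two settings that Proposition \ref{prop:main} does not cover: registers of unbounded size, and errors that involve an environment.

\subsection{The Pauli pair}

The self-correcting sequences of \cite{BGT} for a qubit are built from $g=(\sigma_x,\sigma_z)$. This pair is not self-correcting in the sense of Definition \ref{def:sc}. A word with value $\sigma_x$ contains the letters $x_1^{\pm1}$ an odd number of times. For the errors $e_1=\ii\theta\sigma_x$ and $e_2=0$, its first variation is then an odd multiple of $\ii\theta\sigma_x$. On the other hand, $(1-\sigma_x)\cdot b$ never has a component along $\ii\sigma_x$. Thus these gates yield a corrected identity but not a corrected $\sigma_x$, and the hypothesis $\frac12\Id\in\Lambda$ in Proposition \ref{prop:avg}(ii) cannot be dropped.

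\subsection{Circuits on many qubits}

Consider a register in which each qubit $q$ has gates $\tilde H_q,\tilde T_q\in\PU(2)$, and certain pairs of qubits have a gate $\widetilde{\CZ}_{qq'}\in\PU(4)$. These are faulty versions of $H$, $T$ and $\CZ=\mathrm{diag}(1,1,1,-1)$. The errors may vary arbitrarily from one qubit or pair to another.

\begin{proposition}\label{prop:circ}
There are absolute constants $\delta_*,c,C>0$ with the following property. If every gate is within $\delta\le\delta_*$ of its ideal value, then there is a product frame $V=\bigotimes_qV_q$, with $\dist(V_q,1)\le C\delta$, in which each ideal gate is reproduced within any $\varepsilon<1/2$ by at most $C\log^c(1/\varepsilon)$ faulty gates on the same qubits. The sequences depend only on $\varepsilon$ and on the type of gate.
\end{proposition}

A circuit of $m$ gates is therefore reproduced within $\varepsilon$ with a factor $\mathcal{O}(\log^c(m/\varepsilon))$ in size and depth, and with no additional qubit. The second half of the proof is a discrete counterpart of the result of \cite{CK}.

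\begin{proof}
For $d=2$ the tuple \eqref{eq:std} is $(T^7,T,H)$. Applying Proposition \ref{prop:iter} to $(\tilde T_q^7,\tilde T_q,\tilde H_q)$ gives a frame $V_q$ with $\dist(V_q,1)\le7B\delta$. For each level $n$, it also gives words of length at most $7\ell^n$ that approximate $V_qHV_q^{-1}$ and $V_qTV_q^{-1}$ within $2^{-2^n}$.

Next we apply Proposition \ref{prop:avg} in $\PU(4)$ to
\[
 (H\otimes I,\;T\otimes I,\;I\otimes H,\;I\otimes T,\;\CZ).
\]
The sixteen Pauli operators satisfy the hypothesis of (i). For a Pauli operator $\sigma=\sigma'\otimes\sigma''\ne I$, let $P_\sigma$ be the projection onto the line of $\ii\sigma$. Then $16P_\sigma\in\Lambda$, since it is a signed sum of the sixteen Pauli conjugations. If $\sigma'\neq I$, choose one-qubit Clifford gates $c_\alpha$ taking $\sigma'$ to $\pm\sigma_\alpha$. As in \eqref{eq:sandwich},
\[
 256\,\tau_9P_\sigma=\sum_\alpha(16P_\sigma)\,(c_\alpha^{-1}\gamma^9c_\alpha\otimes I)\,(16P_\sigma)\in\Lambda .
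\]
If $\sigma'=I$, we use the second qubit instead. Summing over $\sigma$ and using \eqref{eq:odd}, we get $\frac12\Id\in\Lambda$.

The Pauli operators and $\CZ$ generate a subgroup $K$ of order $32$. Represent each Pauli operator $\sigma$ by a word $[\sigma]$ in the first four letters. Averaging $z([\sigma])\equiv(1-\sigma)\cdot\mu_K$ over all sixteen gives $\mu_K\equiv\mu_0:=\frac1{16}\sum_\sigma z([\sigma])$, and so $z(x_5)\equiv(1-\CZ)\cdot\mu_0$. Hence there is a positive word $\psi$ with value $\CZ$ and first variation $(1-\CZ)\cdot\mu_0$. This variation vanishes when the first four gates are exact. If $\Psi(Y)$ denotes $\psi$ evaluated at the exact one-qubit gates and at $x_5=Y$, then \eqref{eq:taylor} gives
\[
 \dist(\Psi(Y),\CZ)\le B'\dist(Y,\CZ)^2,\qquad B'=5|\psi|^2 .
\]

In the frame $V_q\otimes V_{q'}$, the faulty two-qubit gate is within $(1+28B)\delta$ of $\CZ$. Choose $\delta_*$ so that this is at most $1/(2B')$ and $7\delta_*\le1/(2B)$. The $n$-th iterate of $\Psi$ is then a word of length at most $|\psi|^n$ whose value is within $2^{-2^n}$ of $\CZ$. Replace its one-qubit letters by the words of level $n+n_0$, where $n_0$ is fixed with $2^{n_0}\ge1+\log_2|\psi|$. This adds an error of at most $|\psi|^n2^{-2^{n+n_0}}\le2^{-2^n}$, and the total length is at most $7\ell^{n+n_0}|\psi|^n$. Taking the least $n$ with $2^n\ge\log_2(2/\varepsilon)$ completes the proof.
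\end{proof}

The frames $V_q$ are felt only when a qubit is prepared or measured. There they cause a bit error with probability at most $p=(C\delta)^2$, however long the circuit is. If extra qubits are available and all pairs are coupled, these errors can be reduced by majority voting, as in \cite{SV}. A ternary tree of depth $j$ of reversible majority gates prepares a qubit with error probability at most $(3p)^{2^j}$, and the same recursive vote on $3^j$ copies reads one out.

\subsection{Coupling to an environment}

Finally, let the faulty gates act on $\C^d\otimes E$, where $E$ is an uncontrolled environment of any finite dimension. This is the type of error considered in \cite{KV}. The motion of the environment cannot be stopped, so each level of \eqref{eq:rec} is now guaranteed to gain only one order.

\begin{proposition}\label{prop:env}
Let $g$ be self-correcting, and let $h_i$ be unitaries on $\C^d\otimes E$ with $\dist(h_i,g_i\otimes I)\le\delta\le1$. For each $n\ge0$ there are unitaries $V$ on $\C^d\otimes E$ and $W_i$ on $E$ such that
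\[
 \dist(V,1)\le C_n\delta,\qquad\dist\big(\phi^{(n)}_i(h),V(g_i\otimes W_i)V^{-1}\big)\le C_n\delta^{n+1},
\]
where $C_n$ depends neither on $E$ nor on $h$ and $\delta$.
\end{proposition}

\begin{proof}
We argue by induction, adding the bound $\dist(W_i,1)=\mathcal{O}(\delta)$ to the statement. For $n=0$, take $V=1$ and $W_i=1$. Assume the statement at level $n$ and change frame so that $V=1$. Up to phases,
\[
 \phi^{(n)}_i(h)=\exp(e_i+I\otimes F_i)\,(g_i\otimes W_i),
\]
where $e_i$ and $F_i$ are skew-Hermitian of norm $\mathcal{O}(\delta^{n+1})$ and the partial trace of $e_i$ over $\C^d$ is zero. After replacing $W_i$ by $e^{F_i}W_i$, the right-hand side is $\exp(e_i)(g_i\otimes W_i)+\mathcal{O}(\delta^{2n+2})$.

The $e_i$ lie in the real tensor product of $\g$ with the Hermitian operators on $E$. Extend $b$ and the $z(\phi_i)$ to this space by tensoring with the identity. The second identity in \eqref{eq:sc} persists. Expanding in a fixed basis of $\g$ shows that $b=b(e)$ is $\mathcal{O}(\delta^{n+1})$, uniformly in $E$. Conjugation by a product of at most $\ell$ of the $I\otimes W_j$ changes $e_i$ and $b$ by $\mathcal{O}(\delta^{n+2})$. With $W_i'=\phi_i(W)$, estimate \eqref{eq:taylor} therefore shows that both $\phi_i^{(n+1)}(h)$ and $e^b(g_i\otimes W_i')e^{-b}$ are equal, up to a phase, to
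\[
 \big(I+b-(g_i\otimes I)\cdot b\big)(g_i\otimes W_i')+\mathcal{O}(\delta^{n+2}).
\]
Since $e^b$ and the $W_i'$ are within $\mathcal{O}(\delta)$ of $1$, the statement holds at level $n+1$.
\end{proof}

A succession of $m$ corrected gates thus equals the ideal operation, tensored with a unitary on $E$, up to an error $2C_n\delta+mC_n\delta^{n+1}$. The first-order error that the no-go theorem imposes is incurred only at the two ends of the computation.

\appendix
\section*{Appendix}

Here we verify the polynomial bounds in Proposition \ref{prop:std}. Call a word \emph{short} if its length is bounded by a polynomial in $d$. Call an element of $\Lambda$ short if it is a sum of polynomially many terms $\pm v(g)$ with $v$ short, and an element of $M$ short if it is $z(r)$ for a short relator $r$. By \eqref{eq:module}, shortness is preserved by sums of polynomially many terms and by products of a bounded number of factors.

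\medskip\noindent
(i) Every signed permutation is the value of a positive word of length $\mathcal{O}(d^2)$. The same then holds for the elements of $K_i$, and we choose the words $[\kappa]$ accordingly. It also holds for the conjugating elements in Step 2.

\medskip\noindent
(ii) We only divide by numbers $2^m\le32d$. For these, the exponent $n=m+v+6$ in Step 2 is $\mathcal{O}(\log d)$. Equations \eqref{eq:sandwich} and \eqref{eq:frame} express $(q/2^m)\Id$ as a sum of $\mathcal{O}(d^3)$ terms, each of length $\mathcal{O}(d^2)$. Since $|\tau_n|\le3$, we have $|q|\le192\,d\,2^m=\mathcal{O}(d^2)$. The B\'ezout coefficients can be bounded by $2^m$ and $|q|$, so $2^{-m}\Id$ is short.

\medskip\noindent
(iii) In the notation of \eqref{eq:omega}, Step 3 amounts to the identity
\[
 z(x_i)-(1-g_i)\cdot b=\omega_{K_i}(x_i)+(1-g_i)\cdot\frac1{|A|}\sum_{a\in A}\big(\omega_A([a])-\omega_{K_i}([a])\big).
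\]
By (i), (ii) and \eqref{eq:omega}, the right-hand side is a short element of $M$. Hence $r_i$ can be chosen short.

\medskip\noindent
(iv) In Step 1 we have $N=d|A|<2d^2$. The relator $u$ in the proof of Proposition \ref{prop:avg}(i) then has length $\mathcal{O}(d^4)$, and the word \eqref{eq:y} has length $\mathcal{O}(d^6)$. Removing the inverse letters from $r_ix_i$ therefore leaves a short word $\phi_i$.

\medskip\noindent
(v) Since $\|z(w)(e)\|\le|w|\max_i\|e_i\|$ and $\Delta$ is a contraction, the maps $\mu_A$, $\mu_{K_i}$ and $t_i$ have norm $\mathcal{O}(d^2)$. The diagonal entries of $t$ add up to zero, and their consecutive differences have norm $\mathcal{O}(d^2)$. Thus $t$ and $b=\mu_A+t$ have norm $\mathcal{O}(d^3)$.

\end{document}
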